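\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{ex}[thm]{Example}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\E{{\mathbb E}}
\def\M{{\mathcal M}}
\def\Mb{\overline{\mathcal M}}
\def\Rb{\overline{R}}
\def\Pol{{\mathcal P}}
\def\Lag{{\mathcal L}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The K\"ahler package for Faber's pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The associative decoration of Kaufmann and Lucas produces surfaces, and its infinity version produces moduli spaces of curves. Faber conjectured that the tautological ring of $\M_g$ behaves like the cohomology of a smooth projective variety of dimension $g-2$. This is now known to fail. We prove that it is true, in every genus, for the quotient of $H^*(\Mb_g)$ by the annihilator of $\lambda_g\lambda_{g-1}$. This algebra satisfies Poincar\'e duality, hard Lefschetz and the Hodge--Riemann relations for $\kappa_1$. The same holds for pointed curves with rational tails and of compact type. It follows that Faber's Lefschetz and positivity predictions hold whenever the tautological ring is Gorenstein, and that they always hold for its Gorenstein quotient in degrees below $g/3$. We also determine the asymptotic rank of Faber's pairing. For $d\le g/2-g^{4/5}$, this rank and the dimension of $R^d(\M_g)$ are both asymptotic to the partition number $p(d)$.
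\end{abstract}

\maketitle

\section*{Introduction}

In \cite{KL}, Kaufmann and Lucas obtain Kontsevich's three geometries by decorating the Feynman category of cyclic operads. In the associative geometry, the pushforward to modular operads records the topological types of surfaces. They leave the infinity versions for later work. By a theorem of Costello \cite{Cos}, the infinity version of this pushforward replaces each topological type by its moduli space. So the question behind the associative decoration is what structure the cohomology of these moduli spaces has.

The most influential proposal is Faber's \cite{Fab}. Although $\M_g$ is not compact, its $\kappa$ classes can be integrated against $\lambda_g\lambda_{g-1}$, which vanishes on the boundary. Faber conjectured that this makes the tautological ring $R^*(\M_g)$ Gorenstein with socle in degree $g-2$. He further conjectured that the ring satisfies hard Lefschetz and Hodge positivity with respect to $\kappa_1$. The Gorenstein property holds for $g\le 23$, but Pixton has shown that it fails for $g=25$ \cite{Pix}. Its analogue for compact type fails as well, see \cite{CLS}.

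We show that the structure Faber predicted exists in every genus, provided that one applies his pairing to all of the cohomology. Put
$$
A^{rt}_{g,n}=H^*(\Mb_{g,n})/\Ann(\lambda_g\lambda_{g-1}),\qquad
A^{ct}_{g,n}=H^*(\Mb_{g,n})/\Ann(\lambda_g).
$$
Our results are the following.

\begin{enumerate}
\item Theorem \ref{mainthm} says that these algebras satisfy hard Lefschetz and the Hodge--Riemann relations, in dimensions $g-2+n$ and $2g-3+n$ respectively. One may use any ample class on $\Mb_{g,n}$, in particular $\kappa_1$.

\item Theorems \ref{gorthm} and \ref{stablethm} give the consequences for tautological rings. For all $g$ and $n$, the Gorenstein property implies hard Lefschetz and Hodge positivity. With no hypothesis, both hold for the Gorenstein quotient of $R^*(\M^{rt}_{g,n})$ in degrees $d<g/3$.

\item Theorem \ref{bettithm} determines the size of the tautological ring up to the middle degree. As $g\to\infty$,
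$$
\dim R^d(\M_g)=(1-o(1))\,p(d)\quad\text{uniformly for } d\le g/2-g^{4/5},
$$
and the rank of Faber's pairing has the same asymptotics. Moreover, for every $g$ and every $d\le (g-2)/2$,
$$
p(d)/(d+1)\le \dim R^d(\M_g)\le p(d).
$$
\end{enumerate}

The first result is proved by writing both Hodge classes as pushforwards of products of nef divisors, and then applying the descent theorem of Cattani--Kaplan--Schmid \cite{CKS} and Kashiwara--Kawai \cite{KK}. The use of projective bundles to obtain Lefschetz theorems for characteristic classes goes back to Bloch and Gieseker \cite{BG}, see also Ross and Toma \cite{RT}. The Hodge bundle is only nef, and descent a priori yields a statement about an auxiliary variety. The observation that makes the method work is that Mumford's relation kills the auxiliary divisors in the descended algebra.

The third result should be compared with Harer stability, which shows that there are no relations for $d\le g/3$. Beyond that range the Faber--Zagier relations \cite{PP} give upper bounds, and ranks of the pairing have been computed in individual genera \cite{Fab,LX,Thesis}. We know of no earlier determination of the asymptotics throughout the lower half. The proof turns a numerical relation into a differential polynomial that vanishes to high order, and then bounds that order.

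Two questions are not settled here. We do not prove hard Lefschetz for the Gorenstein quotient in the degrees between $g/3$ and $g/2$. We also do not decide whether $R^*(\M_g)$ fails to be Gorenstein for all large $g$, although Proposition \ref{testprop} shows that one suitable homology class would imply this.

Section 1 collects the results that we use. Section 2 introduces the two algebras and proves the main theorem. Section 3 treats tautological classes, and Section 4 estimates the rank of the pairing. The applications are in Section 5.

\section*{Convention}
We work over $\mathbb C$. Cohomology and Chow groups have rational coefficients, and moduli spaces are stacks. Tautological rings may be taken in Chow or in cohomology, since all statements hold for both. They are graded by codimension, so $R^d$ maps to $H^{2d}$. The $\kappa$ classes are those of Arbarello and Cornalba. We write $p(d)$ for the number of partitions of $d$, and $p_I(d)$ for the number with all parts at most $I$.

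\section{Pairings and descent}

\subsection{The K\"ahler package, the definition}
Let $H$ be a finite--dimensional graded commutative $\Q$--algebra. Assume that each $H^k$ has a pure Hodge structure of weight $k$, compatible with the product. Let $\phi\colon H^{2D}\to\Q$ be a functional that vanishes outside type $(D,D)$, and extend it by zero to the other degrees. Put
$$
H_\phi=H/\{x:\phi(xy)=0\text{ for all }y\in H\}.
$$
This algebra inherits the Hodge structures, and it satisfies Poincar\'e duality by construction.

\begin{df}
Let $L$ be a real class of type $(1,1)$. The algebra $A=H_\phi$ has the \emph{K\"ahler package} in dimension $D$ for $L$ if the following hold for all $k\le D$.
\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item (Hard Lefschetz) The map $L^{D-k}\colon A^k_{\mathbb R}\to A^{2D-k}_{\mathbb R}$ is bijective.
\item (Hodge--Riemann) If $0\ne x\in A^{a,b}$, $a+b=k$ and $L^{D-k+1}x=0$, then
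$$
(-1)^{k(k-1)/2}\,(\sqrt{-1})^{a-b}\,\phi(L^{D-k}x\bar x)>0 .
$$
\end{enumerate}
Classes of degree $k$ killed by $L^{D-k+1}$ are called \emph{primitive}.
\end{df}

For a rational class of type $(d,d)$, condition (ii) reads $(-1)^d\phi(L^{D-2d}x^2)>0$. This is what Faber calls Hodge positivity.

\subsection{Descent}
We use the following form of the descent theorem, see \cite{CKS,KK} and \cite[\S3]{Cat}.

\begin{thm}\label{descent}
Let $\mathcal K$ be an open convex cone in a vector space of real $(1,1)$--classes. Suppose that $H_\phi$ has the K\"ahler package in dimension $D$ for every $L\in\mathcal K$. Let $T$ be a rational class in the closure of $\mathcal K$, and put $\phi'(x)=\phi(Tx)$. Then $H_{\phi'}$ has the K\"ahler package in dimension $D-1$ for every $L\in \mathcal K$.
\end{thm}

It is essential for us that $T$ may lie on the boundary of the cone. Starting from classical Hodge theory and the ample cone, repeated application gives the next statement.

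\begin{cor}\label{nefcor}
Let $Z$ be a connected smooth projective variety of dimension $N$, and let $T_1,\dots,T_r$ be nef divisor classes. Put $\phi(x)=\int_Z T_1\cdots T_r\,x$. Then $H^*(Z)_\phi$ has the K\"ahler package in dimension $N-r$ for every ample class. \qed
\end{cor}

\subsection{Facts about moduli of curves}\label{factsec}
Let $\E$ be the Hodge bundle on $\Mb_{g,n}$ and let $\lambda_i=c_i(\E)$, so that $\lambda_i=0$ for $i>g$.

\begin{itemize}
\item[(F1)] The bundle $\E$ is nef \cite{Fuj}, and $\kappa_1$ is ample \cite{Cor}.
\item[(F2)] Mumford's relation $c(\E)c(\E^\vee)=1$ holds \cite{Mum}. In particular $\lambda_g^2=0$ for $g\ge1$.
\item[(F3)] There is a finite surjection $Y\to\Mb_{g,n}$ from a connected smooth projective variety, with an action of a finite group $\Gamma$ on $Y$ whose quotient is the coarse moduli space \cite{BP}. Thus $H^*(\Mb_{g,n})=H^*(Y)^\Gamma$.
\item[(F4)] Suppose that a class on $\Mb_{g,n}$ vanishes on the complement of a union of boundary divisors. Then it is a sum of pushforwards along the gluing maps of those divisors \cite[8.2.8]{Del}.
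\item[(F5)] For $3k\le 2g-2$, the group $H^k(\M_{g,n})$ is spanned by monomials in $\kappa$ and $\psi$ classes \cite{Har,Bol,Loo,MW}.
\end{itemize}

\section{The Faber algebras}

\subsection{The construction}
We treat two cases at once, as listed in Table \ref{table1}. In the first, $g\ge2$, $X=\M^{rt}_{g,n}$ is the space of curves with rational tails, $\eps=\lambda_g\lambda_{g-1}$ and $D=g-2+n$. For $n=0$ this space is $\M_g$. In the second, $g\ge1$, $X=\M^{ct}_{g,n}$ is the space of curves of compact type, $\eps=\lambda_g$ and $D=2g-3+n$.

\begin{df}
The \emph{Faber algebra} of $X$ is $A=H^*(\Mb_{g,n})_\phi$, where $\phi(x)=\int_{\Mb_{g,n}}\eps x$. We write $A^{rt}_{g,n}$ and $A^{ct}_{g,n}$ for the two cases.
\end{df}

By Poincar\'e duality on $\Mb_{g,n}$, we have $A=H^*(\Mb_{g,n})/\Ann(\eps)$.

\begin{lem}\label{openlem}
The class of $x\in H^*(\Mb_{g,n})$ in $A$ depends only on the restriction of $x$ to $X$.
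\end{lem}

\begin{proof}
On the divisor of irreducible nodal curves, $\E$ pulls back to a bundle with a trivial quotient, so $\lambda_g$ pulls back to zero. Consider a divisor that splits the genus as $h+h'$ with $h,h'>0$. There $\lambda_g\lambda_{g-1}$ pulls back to
$$
(\lambda_h\otimes\lambda_{h'})(\lambda_{h-1}\otimes\lambda_{h'}+\lambda_h\otimes\lambda_{h'-1}),
$$
which is zero by (F2). Hence $\eps$ vanishes on every divisor in the complement of $X$. Now use (F4) and the projection formula.
\end{proof}

\begin{rmk}
The compact type algebras fit the genus decoration of \cite{KL}. Under a gluing map for a tree, $\lambda_g$ pulls back to the product of the top Hodge classes at the vertices. Hence pullback descends to the Faber algebras, where $\lambda_0=1$ in genus zero. Their duals therefore define a monoidal functor on the stable part of the decorated Feynman category $\mathfrak C_{dec\,\N}$. Its genus zero part is the hypercommutative operad.
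\end{rmk}

\subsection{The main theorem}

\begin{thm}\label{mainthm}
The Faber algebra of $X$ has the K\"ahler package in dimension $D$ for every ample class $L$ on $\Mb_{g,n}$. In particular, $H^*(\Mb_g)/\Ann(\lambda_g\lambda_{g-1})$ has it in dimension $g-2$ for $\kappa_1$.
\end{thm}

\begin{proof}
\textbf{Passing to a variety}: Take $Y$ and $\Gamma$ as in (F3), and keep the notation $\E$, $\eps$, $L$ for the pullbacks to $Y$. The bundle $\E$ is nef and $L$ is ample there. Put $A_Y=H^*(Y)/\Ann(\eps)$. Taking invariants is exact, so $A=A_Y^\Gamma$. The two functionals agree up to a positive factor, and $L$ is invariant. It is therefore enough to prove the theorem for $A_Y$.

\textbf{The Hodge classes as pushforwards}: Let $\pi\colon\mathbb P\to Y$ be the bundle of one--dimensional quotients of $\E$, and put $\xi=c_1(\mathcal O(1))$. The class $\xi$ is relatively ample, and it is nef because $\E$ is nef. By the Segre class formula and (F2),
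$$
\sum_{i\ge0}\pi_*\xi^{g-1+i}=c(\E^\vee)^{-1}=c(\E).
$$
Hence
\begin{equation}\label{segre}
\pi_*\xi^{g-1+i}=\lambda_i\qquad\text{for all }i\ge0 .
\end{equation}

\textbf{Rational tails}: Let $Z=\mathbb P\times_Y\mathbb P$, with the two nef classes $\xi_1$ and $\xi_2$. Define
$$
\Phi(z)=\int_Z\xi_1^{2g-1}\xi_2^{2g-2}\,z .
$$
By Corollary \ref{nefcor}, the algebra $H^*(Z)_\Phi$ has the K\"ahler package for all ample classes on $Z$. Its dimension is
$$
(3g-3+n)+2(g-1)-(4g-3)=D .
$$

We claim that this algebra is $A_Y$. For $x\in H^*(Y)$ and $i,j\ge0$, equation \eqref{segre} gives
\begin{equation}\label{keyeq}
\Phi(\xi_1^i\xi_2^jx)=\int_Y\lambda_{g+i}\,\lambda_{g-1+j}\,x .
\end{equation}
If $i>0$ or $j>1$, the right side vanishes because $\E$ has rank $g$. If $(i,j)=(0,1)$, it vanishes because $\lambda_g^2=0$. The classes $\xi_1^i\xi_2^jx$ span $H^*(Z)$. So $\Phi$ kills the ideal $(\xi_1,\xi_2)$, and both $\xi_1$ and $\xi_2$ are zero in $H^*(Z)_\Phi$. It follows that $H^*(Y)\to H^*(Z)_\Phi$ is onto. By the case $i=j=0$ of \eqref{keyeq}, its kernel consists of the $x$ with $\int_Y\eps xy=0$ for all $y\in H^*(Y)$. This proves the claim. The identification respects the Hodge structures and the functionals.

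It remains to choose the ample class. The class $\xi_1+\xi_2$ is relatively ample, so $tL+\xi_1+\xi_2$ is ample on $Z$ for large $t$. Its image in $A_Y$ is $tL$. Thus $A_Y$ has the K\"ahler package for $L$.

\textbf{Compact type}: Take $Z=\mathbb P$ and $\Phi(z)=\int_Z\xi^{2g-1}z$. The dimension is now $(3g-3+n)+(g-1)-(2g-1)=D$. We have $\Phi(\xi^ix)=\int_Y\lambda_{g+i}x$, which vanishes for $i>0$. The rest of the argument is unchanged.
\end{proof}

\begin{cor}\label{hodgecor}
The rational Hodge classes in $A$ form a Gorenstein ring with socle in codimension $D$. It satisfies hard Lefschetz and Hodge positivity for $\kappa_1$.
\end{cor}

\begin{proof}
The Lefschetz isomorphisms for $\kappa_1$ are morphisms of rational Hodge structures. So the Hodge classes have a Lefschetz decomposition. The form $\phi(\kappa_1^{D-2d}xy)$ is definite on each summand in codimension $d$, and the summands are orthogonal. Hence the pairing is perfect.
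\end{proof}

\section{Tautological classes}

\subsection{The Gorenstein property implies the rest}

\begin{nota}
Let $R$ be the tautological ring of $X$. By Lemma \ref{openlem} it maps to $A$, and we write $\Rb$ for its image. Let $G$ be the \emph{Gorenstein quotient}, that is, the quotient of $R$ by the radical of the pairing $\phi(xy)$. There are surjections
$$
R\twoheadrightarrow\Rb\twoheadrightarrow G .
$$
Faber's Gorenstein conjecture for $X$ says that $R=G$.
\end{nota}

\begin{thm}\label{gorthm}
Let $L$ be a rational ample class on $\Mb_{g,n}$.
\begin{enumerate}
\item For $2d\le D$, the map $L^{D-2d}\colon\Rb^d\to\Rb^{D-d}$ is injective.
\item The following are equivalent: $\Rb=G$; $\dim\Rb^d=\dim\Rb^{D-d}$ for all $d$; $\Rb$ satisfies hard Lefschetz. When they hold, $\Rb$ satisfies Hodge positivity.
\item If $R$ is Gorenstein, then it satisfies hard Lefschetz and Hodge positivity.
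\end{enumerate}
\end{thm}

\begin{proof}
Divisor classes are tautological, so $L$ acts on $\Rb\subset A$. Part (1) is then immediate from Theorem \ref{mainthm}.

If $\Rb=G$, its dimensions are symmetric. If they are symmetric, then (1) gives hard Lefschetz. Finally, suppose that hard Lefschetz holds. Then $\Rb$ has a Lefschetz decomposition, and its primitive classes are primitive in $A$. Hence Hodge positivity holds. As in Corollary \ref{hodgecor}, the pairing on $\Rb$ is perfect, so $\Rb=G$. This proves (2).

Under the hypothesis of (3) we have $R=\Rb=G$, and (2) applies.
\end{proof}

For example, part (3) applies to $\M_{2,n}^{rt}$ and to $\M_{1,n}^{ct}$ for all $n$, by Tavakol's theorems \cite{Tav1,Tav2}.

\subsection{An unconditional range}

\begin{thm}\label{stablethm}
Let $X=\M^{rt}_{g,n}$, and suppose that $3d\le g-1$ and $2d\le D$. Then
$$
A^{2d}=\Rb^d=G^d,\qquad A^{2D-2d}=\Rb^{D-d}=G^{D-d}.
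$$
In degree $d$, the ring $G$ satisfies hard Lefschetz and Hodge positivity for every rational ample class.
\end{thm}

\begin{proof}
We first show, by induction on $n$, that $A^k$ is spanned by tautological classes when $3k\le2g-2$. Let $x\in H^k(\Mb_{g,n})$. By (F5) and (F4), $x$ is a polynomial in $\kappa$ and $\psi$ classes plus pushforwards from boundary divisors. By the proof of Lemma \ref{openlem}, only the divisors $\Mb_{g,n'}\times\Mb_{0,n-n'+2}$ with $n'<n$ contribute to $A$. On these, $\eps$ is pulled back from the first factor. So the pushforward to $A$ factors through $A^{rt}_{g,n'}\otimes H^*(\Mb_{0,n-n'+2})$. The first factor is tautological in the relevant degrees by induction, and the second is tautological by \cite{Kee}.

Thus $A^{2d}=\Rb^d$, and hard Lefschetz gives $A^{2D-2d}=\Rb^{D-d}$. These two spaces are perfectly paired, so they equal $G^d$ and $G^{D-d}$. The same holds with $d-1$ in place of $d$. Hence a class in $G^d$ is primitive in $G$ exactly when it is primitive in $A$. The last assertion now follows from Theorem \ref{mainthm}.
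\end{proof}

\begin{rmk}
The last paragraph of the proof works whenever the Hodge classes of $A$ in codimensions $d$ and $d-1$ are tautological. So if the Gorenstein quotient of $R^*(\M_g)$ ever violates hard Lefschetz or Hodge positivity, then $\M_g$ has a non--tautological cohomology class of degree at most $g-2$.
\end{rmk}

\section{The rank of the pairing}

From now on $X=\M_g$ with $g\ge3$, and $m=2g-2$. For $d+e=g-2$, let $r(g,d)=\dim G^d$ be the rank of the pairing between the $\kappa$ polynomials of degrees $d$ and $e$. Thus $r(g,d)=r(g,e)$.

\subsection{A generating function}
Faber's intersection number formula was proved in \cite{GP,Giv} and again in \cite{LX2}. It says that for $a_i\ge1$ with $\sum a_i=g-2$,
\begin{equation}\label{faberform}
\int_{\Mb_{g,n}}\lambda_g\lambda_{g-1}\prod_{i=1}^n\psi_i^{a_i+1}
=c_g\,\frac{(2g-3+n)!}{\prod_i(2a_i+1)!!},
\end{equation}
where $c_g>0$ depends only on $g$.

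Introduce variables $s_i$ of weight $i$, and define $h_a$ by
$$
\sum_{a\ge0}h_az^a=\exp\Big(-\sum_{i\ge1} s_iz^i\Big).
$$
Then $h_0=1$, and $h_1,h_2,\dots$ are free generators of $\Q[s]$. For a power series $f$ in these variables, let $[f]_i$ be its part of weight $i$. The \emph{order} of $f$ is the least $i$ with $[f]_i\ne0$.

Extend the double factorial to negative odd integers by the rule $(2k+1)!!=(2k+1)(2k-1)!!$. For $j\in\Z$ put
$$
U_j=\sum_{a\ge0}\frac{h_a}{(2a+2j+1)!!},\qquad U=U_0,\qquad \rho_j=U_j/U .
$$
All of these series are units. Let $\Pol_e$ be the space of polynomials in indeterminates $t_1,t_2,\dots$ that are homogeneous of degree $e$, where $\deg t_j=j$. We write $P(\rho)$ for the series obtained by substituting $t_j=\rho_j$.

\begin{lem}\label{ranklem}
For $d+e=g-2$, the number $r(g,d)$ is the rank of the map
$$
\Pol_e\to\Q[h]_d,\qquad P\mapsto[U^{-m}P(\rho)]_d .
$$
\end{lem}

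\begin{proof}
Let $\pi_n\colon\Mb_{g,n}\to\Mb_g$ be the forgetful map. The standard conversion between $\kappa$ and $\psi$ classes \cite{KMZ,MZ} is
$$
\exp\Big(\sum_{i\ge1}s_i\kappa_i\Big)=\sum_{n\ge0}\frac1{n!}\,\pi_{n*}\prod_{j=1}^n\Big(-\sum_{a\ge1}h_a\psi_j^{a+1}\Big).
$$
With \eqref{faberform} and the binomial theorem, it gives
$$
F:=\phi\Big(\exp\sum_i s_i\kappa_i\Big)=c_g\,(2g-3)!\,[U^{-m}]_{g-2}.
$$
Put $\partial_j=\partial/\partial s_j$. If $Q$ is a $\kappa$ polynomial of degree $e$, the coefficients of $Q(\partial)F$ are its pairings with the monomials of degree $d$, up to factorials. So $r(g,d)$ is the dimension of the space of all $[Q(\partial)U^{-m}]_d$.

Since $\partial_jh_a=-h_{a-j}$, we have $\partial_jU_k=-U_{j+k}$. Hence
$$
\partial_{j_1}\cdots\partial_{j_l}U^{-m}=U^{-m}\big(m(m+1)\cdots(m+l-1)\,\rho_{j_1}\cdots\rho_{j_l}+\cdots\big),
$$
where the omitted monomials have the same degree and fewer factors. By triangularity, the series $Q(\partial)U^{-m}$ are exactly the series $U^{-m}P(\rho)$ with $P\in\Pol_e$.
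\end{proof}

\subsection{A bound on the order of vanishing}

\begin{lem}\label{zerolem}
Let $j_0=0,j_1,j_2,\dots$ be distinct integers, and give the indeterminate $t_{j_r}$ the \emph{height} $r$. Let $P$ be a nonzero polynomial in $t_{j_1},t_{j_2},\dots$ whose monomials have total height at most $W$. Then $P(\rho)$ is nonzero and has order at most $W$.
\end{lem}

\begin{proof}
For each $r$, the matrix $\big(1/(2a+2j_b+1)!!\big)_{0\le a,b\le r}$ is invertible. To see this, multiply column $b$ by $(2r+2j_b+1)!!$. The entry in row $a$ becomes $\prod_{l=a+1}^r(2j_b+2l+1)$, which is a polynomial of exact degree $r-a$ in $j_b$. So the determinant is a nonzero multiple of a Vandermonde determinant.

Hence for $r\ge1$ some linear combination $V_r$ of $U_{j_0},\dots,U_{j_r}$ equals $h_r$ plus terms of higher weight. The coefficient of $U_{j_r}$ in it is nonzero, because the matrix for $r-1$ is invertible. Put $v_r=V_r/U$. Then $v_r$ also equals $h_r$ plus terms of higher weight. The $\rho_{j_r}$ and the $v_r$ are related by an invertible triangular affine substitution.

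Thus $P(\rho)=P'(v_1,v_2,\dots)$, where $P'$ is a nonzero polynomial whose monomials have weight at most $W$ if $v_r$ has weight $r$. Let $P''$ be the part of $P'$ of lowest weight. The lowest term of $P(\rho)$ is then $P''(h_1,h_2,\dots)\ne0$.
\end{proof}

\subsection{Leading terms}
Let $B(e,d)\subset\Q[h]_d$ be the space of all $[P(\rho)]_d$, where $P\in\Pol_e$ and $P(\rho)$ has order at least $d$. Multiplication by $t_1$ shows that $B(e,d)\subset B(e+1,d)$. Since $U$ has constant term $1$, Lemma \ref{ranklem} gives
\begin{equation}\label{leadeq}
r(g,d)\ge\dim B(e,d)\qquad\text{whenever }d+e\le g-2 .
\end{equation}

\begin{prop}\label{sumprop}
If $2d\le g-2$, then $\sum_{i\le d}r(g,i)\ge p(d)$.
\end{prop}

\begin{proof}
Filter $\Pol_d$ by the order of $P(\rho)$. The graded pieces are the spaces $B(d,i)$. By Lemma \ref{zerolem} with $j_r=r$, every nonzero element has order at most $d$. So $\sum_{i\le d}\dim B(d,i)=p(d)$. Now apply \eqref{leadeq}.
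\end{proof}

The next statement is the numerical counterpart of the absence of relations in the stable range. We include a proof, without claiming priority for it.

\begin{prop}\label{freeprop}
If $3d\le g-2$, then $r(g,d)=p(d)$.
\end{prop}

\begin{proof}
By \eqref{leadeq} it suffices to show that $B(2d,d)=\Q[h]_d$. Let $\mathcal Q_e$ be the space of the series $\rho_1^{-e}P(\rho)$ with $P\in\Pol_e$. These spaces increase with $e$, contain $1$, and satisfy $\mathcal Q_e\mathcal Q_{e'}\subset\mathcal Q_{e+e'}$. For every partition $\mu$ of $d\ge1$ we construct $q_\mu\in\mathcal Q_{2d}$ equal to $\prod_i h_{\mu_i}$ plus terms of higher weight. We use induction on $d$.

If $\mu$ has at least two parts, take the product of the $q_{(\mu_i)}$. This series has no constant or linear terms in the $h_a$.

For $\mu=(d)$, consider $\rho_j/\rho_1^j=U_jU_0^{j-1}/U_1^j$ for $2\le j\le2d$. Divide it by its constant term and subtract $1$. The result $u_j\in\mathcal Q_{2d}$ has linear part
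$$
\sum_{a\ge1}\big(f_a(j)-jf_a(1)+(j-1)f_a(0)\big)h_a,\qquad f_a(j)=\prod_{l=1}^a\frac1{2j+2l+1}.
$$
The matrix of the coefficients with $a\le d$ has rank $d$. Otherwise a nontrivial combination $f$ of $f_1,\dots,f_d$ would agree with an affine function $\ell$ at $j=0,\dots,2d$. The rational function $f-\ell$ has a numerator of degree at most $d+1$ and has $2d+1$ zeros, so it vanishes. Since $f$ tends to zero at infinity, $f=0$. This is impossible, because the $f_a$ have distinct orders of decay.

So some combination of the $u_j$ has linear part $h_d$ plus terms of higher weight. Remove its nonlinear terms of weight at most $d$, in increasing order of weight, by subtracting multiples of the products already constructed. This leaves the linear part unchanged and produces $q_{(d)}$.
\end{proof}

\subsection{Polynomials without large parts}

\begin{prop}\label{elprop}
Let $I$ and $b$ be positive integers with
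$$
2d+d/b+(b+1)I\le g-2 .
$$
Then $r(g,d)\ge p_I(d)$.
\end{prop}

\begin{proof}
Put $e=g-2-d$. Let $P\in\Pol_d$ be nonzero and involve only $t_1,\dots,t_I$. By Lemma \ref{ranklem} with $d$ and $e$ exchanged, it is enough to show that $[U^{-m}P(\rho)]_e\ne0$. Suppose that it vanishes.

\textbf{A residue}: Treat $h_0$ as a further invertible variable, and put
$$
y_j=\sum_{a\ge0}h_a\,\delta_{j,a},\qquad \delta_{j,a}=\frac{x^{a+j+1/2}}{(2a+2j+1)!!},\qquad \nabla=2\frac{d}{dx}.
$$
Then $\nabla\delta_{j,a}=\delta_{j-1,a}$ and $\nabla y_j=y_{j-1}$ for all $j\in\Z$. Consider
$$
\Lag=y_0^{-m}\,P(y_1/y_0,\dots,y_I/y_0).
$$
At $h_0=1$ this equals $x^{-e-1}\sum_i[U^{-m}P(\rho)]_i\,x^i$, so its residue at $x=0$ vanishes. Since $\Lag$ is homogeneous of degree $-m$ in the $h_a$, the residue vanishes for all $h_0$.

\textbf{The first variation}: Differentiate the residue with respect to $h_a$, for $a\ge0$. Using $\delta_{j,a}=\nabla^{I-j}\delta_{I,a}$ and integrating by parts, we obtain
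\begin{equation}\label{eleq}
\Res_{x=0}\,\delta_{I,a}\,\mathcal E\,dx=0,\qquad
\mathcal E=\sum_{j=0}^I(-\nabla)^{I-j}\frac{\partial\Lag}{\partial y_j}.
\end{equation}

Regard $\mathcal E$ as an expression in independent symbols $y_{-I},\dots,y_I$. It has the form $y_0^{-m-1}P^\sharp(y_j/y_0)$, where $P^\sharp$ is a polynomial in the $t_j$ with $0<|j|\le I$. Each application of $\nabla$ lowers one index by one. So in every monomial of $P^\sharp$, the indices sum to $d-I$, the positive indices sum to at most $d$, and the negative indices sum to at least $-I$.

The polynomial $P^\sharp$ is nonzero. Indeed, $y_{-I}$ occurs only in the summand $j=0$ of $\mathcal E$, and its coefficient is $(-1)^I\partial^2\Lag/\partial y_0^2$. This does not vanish, because $\Lag$ is nonzero and contains only negative powers of $y_0$.

\textbf{The order of vanishing}: Substitute the series and set $h_0=1$. Then
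$$
\mathcal E=x^{-e-I-3/2}\sum_{i\ge0}[U^{-m-1}P^\sharp(\rho)]_i\,x^i .
$$
Equation \eqref{eleq} says that the term with $i=e-a$ vanishes. Taking $a=0,\dots,e$ shows that $P^\sharp(\rho)$ has no terms of weight at most $e$.

Now list the integers as $0,1,2,\dots$, with $-k$ inserted directly after $bk$ for each $k\ge1$. In the sense of Lemma \ref{zerolem}, $t_j$ has height at most $j+j/b$ for $j>0$, and $t_{-k}$ has height $(b+1)k$. Every monomial of $P^\sharp$ therefore has height at most $d+d/b+(b+1)I\le e$. This contradicts Lemma \ref{zerolem}.
\end{proof}

\section{Applications}

\subsection{The Betti numbers of the tautological ring}

\begin{thm}\label{bettithm}\mbox{}
\begin{enumerate}
\item As $g\to\infty$, both $\dim R^d(\M_g)$ and $r(g,d)$ are $(1-o(1))\,p(d)$, uniformly for $0\le d\le g/2-g^{4/5}$.
\item For $2d\le g-2$, the map $\kappa_1^{g-2-2d}\colon R^d(\M_g)\to R^{g-2-d}(\M_g)$ has rank at least $p(d)/(d+1)$. In the range of {\rm(1)}, its rank is $(1-o(1))\,p(d)$.
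\item The Gorenstein quotient satisfies $\log\dim G\sim\pi\sqrt{g/3}$.
\end{enumerate}
\end{thm}

\begin{proof}
We have $r(g,d)\le\dim\Rb^d\le\dim R^d\le p(d)$.

For (1), take $I=\lceil g^{1/2}\log^2g\rceil$ and $b=\lceil g^{1/4}/\log g\rceil$. Then $d/b+(b+1)I=O(g^{3/4}\log g)$. So Proposition \ref{elprop} applies throughout the stated range once $g$ is large. If $d\le I$, then $p_I(d)=p(d)$. Otherwise $d$ is large and $I\ge\sqrt d\,\log^2 d$. By the theorem of Erd\H{o}s and Lehner \cite{EL}, almost all partitions of $d$ have largest part $O(\sqrt d\log d)$. Hence $p_I(d)=(1-o(1))\,p(d)$ uniformly.

For (2), Theorem \ref{gorthm}(1) shows that the rank is at least $\dim\Rb^d$. It also shows that $\kappa_1^{d-i}\colon\Rb^i\to\Rb^d$ is injective for $i\le d$. Thus $\dim\Rb^d\ge r(g,i)$ for all $i\le d$. By Proposition \ref{sumprop}, one of these $d+1$ numbers is at least $p(d)/(d+1)$. The second assertion follows from (1).

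For (3), let $d=\lfloor g/2\rfloor-1$. Proposition \ref{sumprop} and the symmetry of $r$ give $p(d)\le\dim G\le(g-1)\,p(d)$. Now use $\log p(d)\sim\pi\sqrt{2d/3}$.
\end{proof}

\begin{rmk}
The quotient of $\Q[\kappa_1,\kappa_2,\dots]$ by the Faber--Zagier relations surjects onto $R^*(\M_g)$ and is conjectured to equal it \cite{PP}. Part (1) shows that the two have asymptotically the same dimensions in the stated range. The slope $1/2$ is optimal for $r(g,d)$, since $r(g,d)\le p(g-2-d)$.
\end{rmk}

\subsection{Lefschetz and positivity for the stable cohomology}

\begin{cor}
Let $3d\le g-2$. Then
$$
\kappa_1^{g-2-2d}\colon H^{2d}(\M_g)\to H^{2g-4-2d}(\M_g)
$$
is injective. The form $\phi(\kappa_1^{g-2-2d}xy)$ on $H^{2d}(\M_g)$ is nondegenerate of signature $\sum_{i=0}^d(-1)^i\big(p(i)-p(i-1)\big)$, where $p(-1)=0$.
\end{cor}

\begin{proof}
By (F5) and Proposition \ref{freeprop}, we have $H^{2i}(\M_g)=A^{2i}$ for $i\le d$, and this space has dimension $p(i)$. Its primitive part has dimension $p(i)-p(i-1)$. Apply Theorem \ref{mainthm}.
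\end{proof}

\begin{ex}
The ring $R^*(\M_6)$ is Gorenstein with $D=4$ \cite{Fab}. Formula \eqref{faberform} gives
$$
\kappa_1^4=\tfrac{73728}{5}\,\kappa_4,\qquad \kappa_1^2\kappa_2=\tfrac{4064}{5}\,\kappa_4,\qquad \kappa_2^2=\tfrac{226}{5}\,\kappa_4 .
$$
There is one primitive class in degree $0$, none in degree $1$ and one in degree $2$. So Theorem \ref{gorthm} says that the form on $R^2$ is positive definite. Indeed $73728\cdot226-4064^2=146432>0$.
\end{ex}

\subsection{A test for the failure of the Gorenstein property}
We return to the associative envelope. Let $\M_h^1$ be the moduli space of genus $h$ surfaces with one parametrized boundary circle. For $x\in H_{2d}(\M^1_h)$, put $f_x(s)=\langle\exp\sum s_i\kappa_i,x\rangle$. Gluing two such surfaces to a trivalent planar corolla is the boundary connected sum. The $\kappa$ classes are additive under it \cite{Mil}, so $f_{xy}=f_xf_y$.

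\begin{prop}\label{testprop}
Suppose that there is a class $x\in H_{2d}(\M^1_h)$ with $2d>h$, such that $f_x$ is nonzero and independent of $s_1$. Then $R^*(\M_g)$ is not Gorenstein for any $g\ge h^2$.
\end{prop}

\begin{proof}
Write $g=qh+k$ with $0\le k<h\le q$. Glue a fixed surface of genus $k$ to $x^q$ and close the boundary with a disc. The resulting class has generating function $f_x^q$. It gives a nonzero functional on $R^{qd}(\M_g)$ that kills the multiples of $\kappa_1$. But $2qd\ge qh+q>g$. If $R^*(\M_g)$ were Gorenstein, Theorem \ref{gorthm} would make every class of this degree a multiple of $\kappa_1$.
\end{proof}

We do not know whether such a class exists.

\section*{Table}
\begin{table}[h]
\begin{tabular}{llll}
$X$&$\eps$&nef product on $Z$&$D$\\
\hline
$\M_g$&$\lambda_g\lambda_{g-1}$&$\xi_1^{2g-1}\xi_2^{2g-2}$&$g-2$\\
$\M^{rt}_{g,n}$&$\lambda_g\lambda_{g-1}$&$\xi_1^{2g-1}\xi_2^{2g-2}$&$g-2+n$\\
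$\M^{ct}_{g,n}$&$\lambda_g$&$\xi^{2g-1}$&$2g-3+n$
\end{tabular}
\caption{\label{table1}The pairings and the dimensions of their Faber algebras}
\end{table}

\end{document}
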